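# Maximality of plurisubharmonic functions is not a local property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer Błocki's question whether maximality of plurisubharmonic functions is a local notion. It is not, in any dimension $n\ge2$. We construct a plurisubharmonic function on $\mathbb C^n$ that is maximal on an open set if and only if that set does not contain the closed unit ball. Its growth can be bounded by any prescribed rate faster than logarithmic. This is sharp: we also prove that maximality is local for functions of logarithmic growth.

## 1. Introduction

Throughout, $n\ge 2$ and "psh" means plurisubharmonic. We write $\|\cdot\|$ for the Euclidean norm, $|\cdot|$ for the maximum norm, $\mathbb B$ for the open Euclidean unit ball, and $S=\partial\mathbb B$. For a bounded open set $G$, let $\mathcal P(G)$ be the set of upper semicontinuous functions $\overline G\to[-\infty,\infty)$ that are psh in $G$.

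Following Sadullaev [S], a psh function $u$ is **maximal** on an open set $\Omega\subset\mathbb C^n$ if, for all open $G\Subset\Omega$ and all $v\in\mathcal P(G)$,
$$v\le u\ \text{ on }\partial G\quad\Longrightarrow\quad v\le u\ \text{ on }G.$$
Equivalently, every psh $v\ge u$ on $\Omega$ that equals $u$ off a compact set equals $u$ everywhere. (For the equivalence, extend $\max(u,v)$ from $G$ by $u$.) The function is **locally maximal** if it is maximal on a neighbourhood of each point.

Błocki asked whether every locally maximal function is maximal. This is Question 3 in the problem list of Dinew, Guedj and Zeriahi [DGZ], and it is still recorded as open in [DT].

### Previous results

The answer was known to be positive for:

- locally bounded functions (Bedford–Taylor [BT1, BT2]);
- functions in the domain of definition of the Monge–Ampère operator (Błocki [B2, B3]);
- functions with locally analytic singularities (Do–Hiep [DH1]);
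- functions in dimension two whose singularities are locally analytic up to a Cegrell-class error (Do–Hiep [DH2]).

El Kadiri [EK] treats finite-valued functions. Counterexamples were known on certain non-Stein manifolds [DH2, DT]. They are caused by compact pseudoconcave sets, which do not exist in $\mathbb C^n$.

### New results

**Theorem A.** *Let $\omega:\mathbb C^n\to\mathbb R$ be continuous, with $\omega(z)/\log\|z\|\to+\infty$ as $z\to\infty$. There is a psh function $u\not\equiv-\infty$ on $\mathbb C^n$, with $u\le\omega$, such that for every open $\Omega\subset\mathbb C^n$,*
$$u\text{ is maximal on }\Omega\iff\overline{\mathbb B}\not\subset\Omega .$$

For example, $u$ is maximal on the complement of each point of $\overline{\mathbb B}$, but not on $\mathbb C^n$. By translation and scaling, **every nonempty open subset of $\mathbb C^n$ carries a locally maximal psh function that is not maximal.**

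**Theorem B.** *Let $u\not\equiv-\infty$ be locally maximal on a domain $\Omega\subset\mathbb C^n$. Suppose there are locally bounded psh functions $u_j\downarrow u$ on $\Omega$ such that $\liminf_j\int_K(dd^cu_j)^n<\infty$ for every compact $K\subset\Omega$. Then $u$ is maximal.*

*In particular, a psh function on $\mathbb C^n$ with $u\le A\log^+\|z\|+C$ is maximal on every domain on which it is locally maximal.*

Thus the growth condition in Theorem A cannot be lowered to logarithmic growth. Theorem B also contains the main theorem of [DH1], since for analytic singularities the measures $(dd^c\max(u,-j))^n$ converge weakly [ABW].

### The method

Harvey and Lawson [HL] showed that the potential theory of a minimal subequation, such as the one defining psh functions, is governed by its pluriharmonic functions. Supersolutions are detected by local comparison with pluriharmonics [HL, Theorem 6.4]. Solutions are envelopes of functions that are *locally* finite maxima of pluriharmonics [HL, Theorem 9.3]. The advantage of local maxima is that they can be cut and glued.

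Our counterexample is also a limit of such local maxima. Maxima of at most $n$ pluriharmonics serve as barriers from above. For $n=2$ the basic barrier is
$$\tfrac1k\log\max\big(|x|^k,\ |xy^k+h(y)^k|\big).$$
For $h$ small and $k$ large, it resembles $\log\max(|x|,|y|)$ away from the curve $x=0$. However, its poles lie on that curve at the zeros of $h$, and need not be near the origin.

This lets us move a logarithmic pole into any prescribed small ball in $\mathbb B$, at an arbitrarily small cost on $S$. Moving all poles infinitely often yields local maximality. Since the costs are summable, maximality on neighbourhoods of $\overline{\mathbb B}$ still fails.

The displacement of zeros is reminiscent of dynamic intersection theory [F, Chapter 11]. Lemma 2 is in the spirit of approximation results of Bishop, Nivoche and Poletsky [Bi, N, P].

## 2. Two lemmas

The first lemma is classical.

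**Lemma 1.** *Let $G$ be bounded and open. Let $m:\overline G\to\mathbb R$ be continuous and, locally in $G$, a maximum of at most $n$ pluriharmonic functions. If $v\in\mathcal P(G)$ and $v\le m$ on $\partial G$, then $v\le m$ on $G$.*

*Proof.* Otherwise, for small $\eta>0$, the function $v-m+\eta\|z\|^2$ attains a finite maximum at some $z_0\in G$. Near $z_0$ write $m=\max_{j\le l}\operatorname{Re}g_j$, where $l\le n$, the $g_j$ are holomorphic, and $g_j(z_0)=m(z_0)$.

The analytic set $\{g_1=\dots=g_l\}$ has positive dimension at $z_0$, so it contains a nonconstant analytic disc centred at $z_0$. On this disc $v-m$ is subharmonic, and $\|z\|^2$ satisfies the strict submean inequality at the centre. This contradicts the maximum at $z_0$. ∎

Let $\mathcal C$ be the class of continuous psh functions $\mathbb C^n\to\mathbb R$ that equal $A\log|z|+A_0$ outside a compact set, for some $A>0$ and $A_0\in\mathbb R$.

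**Lemma 2.** *Let $u\in\mathcal C$ and $\delta>0$. There are $\nu>0$ and a polynomial map $\Phi:\mathbb C^n\to\mathbb C^n$ such that*
$$\nu\log|\Phi|\le u\ \text{ on }\mathbb C^n,\qquad \nu\log|\Phi|\ge u-\delta\ \text{ on }S.$$
*Moreover $\Phi(0)\ne0$, and $\Phi$ has finitely many zeros, all nondegenerate.*

*Proof.* We use Siciak's theorem [K, Theorem 5.1.6]. It says that a continuous, absolutely homogeneous psh function which is positive off the origin is the supremum of its minorants $|P|^{1/\deg P}$, with $P$ a homogeneous polynomial. This applies to the continuous extension of $|t|\exp(u(z/t)/A)$ to $\mathbb C^{n+1}$.

Set $t=1$, use compactness of $S$, and take powers to equalize degrees. After multiplying by constants, we obtain polynomials $f=(f_1,\dots,f_l)$ and $\nu_0>0$ with
$$\nu_0\log|f|\le u-\delta/3\ \text{ on }\mathbb C^n,\qquad \nu_0\log|f|\ge u-2\delta/3\ \text{ on }S.$$

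Put $f^k=(f_1^k,\dots,f_l^k)$. Let $\Theta$ be a random $n\times l$ matrix with independent entries, uniformly distributed in the unit disc. The map $\Theta f^k/|f|^k$ is $Ck$-Lipschitz on $S$, with $C$ independent of $k$ and $\Theta$. At a fixed point of $S$, it has norm at most $\eta$ with probability at most $\eta^{2n}$.

The sphere has an $\eta/(2Ck)$-net with $O((k/\eta)^{2n-1})$ points. Take $\eta=k^{-2n}$. The probability that the norm is at most $\eta$ at some point of the net is then $O(1/k)$. So for large $k$ there is a matrix $\Theta$ with
$$|\Theta f^k|\ge\tfrac12k^{-2n}|f|^k\ \text{ on }S,\qquad |\Theta f^k|\le l|f|^k\ \text{ on }\mathbb C^n.$$

With $\nu=\nu_0/k$ and $k$ large, $\Theta f^k$ satisfies both required inequalities with a margin of $\delta/6$. Subtract from it a small regular value different from $\Theta f^k(0)$. The inequalities persist, since $u$ is bounded below. The zeros are now nondegenerate, and a discrete algebraic set is finite. ∎

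## 3. Moving one pole

For $0<\varepsilon<1$ put
$$\lambda_\varepsilon(z)=\varepsilon\log(e+\|z\|)+2\log^+(\varepsilon\|z\|).$$
Then $\varepsilon\le\lambda_\varepsilon\le3\log(e+\|z\|)$, and $\lambda_\varepsilon\to0$ locally uniformly as $\varepsilon\to0$.

In this section we fix:

- an open ball $B\subset\mathbb B$ and a closed ball $D$ centred at $0$;
- numbers $0<a<1$, $K\ge0$ and $0<\varepsilon<1$, with $\lambda_\varepsilon\le1$ on $D$;
- a polynomial map $\Phi:\mathbb C^n\to\mathbb C^n$ with a nondegenerate zero $p\ne0$, and $U=\log|\Phi|$;
- an open ball $V\subset D$ centred at $p$, with $\overline V\cap S=\emptyset$, on which $U\le aU-1$. In particular $U<0$ on $V$.

**Lemma 3.** *There are $\sigma,A_1>0$ and balls $V'\Subset V''\Subset V$ centred at $p$ with the following property. For every sufficiently large integer $k$, there is a function $w$ on $\Omega_k=\{\|z\|<e^{\sigma k}\}$ satisfying (W1)–(W4), where $\mu=\min_{\partial V'}aU$.*

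**(W1)** *$w|_V$ is psh. There is a psh function $\widehat w$ on $\Omega_k\setminus\overline{V''}$ such that $w=U+\widehat w$ on $V\setminus\overline{V''}$ and $w=\widehat w$ off $V$. Both $w|_V$ and $\widehat w$ are continuous with values in $[-\infty,\infty)$.*

**(W2)** *$w\le\lambda_\varepsilon$ on $\Omega_k$, $w\le aU$ on $V\setminus V'$, and $w\le\mu$ on $\overline{V'}$.*

**(W3)** *There is $\psi\in\mathcal P(\mathbb B)$ with $\psi\le0$, $\psi(0)>-\varepsilon$, and $w\ge\psi$ on $S$.*

**(W4)** *If $G\subset D\setminus B$ is open, $v\in\mathcal P(G)$, and $v\le\max(w+K,-A_1k)$ on $\partial G$, then $v\le\mu$ on $\overline G\cap\overline{V'}$.*

*Proof.* We choose the geometric data first, then a small radius $\rho$, then a large integer $M$, and finally $k$. The constants $C_0,\dots,C_3$ do not depend on $M$ or $k$. Write $z=(z_1,z',z_n)$. For $n=2$, omit all terms involving $z'$ or $x'$.

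### Step 1. A curve through $p$

We define polynomials $x=(x_1,x')\in\mathbb C\times\mathbb C^{n-2}$ and $y\in\mathbb C$, and a function $b$. They involve a constant $c>0$ fixed below.

*Outer case: $\|p\|>1$.* After a unitary change of coordinates, $p=(s,0,0)$ with $s>1$. Put
$$x_1=z_1-s,\qquad x'=cz',\qquad y=z_n,\qquad b\equiv\tfrac12,\qquad\sigma=1.$$

*Inner case: $0<\|p\|<1$.* Choose $q\in B\setminus\mathbb Cp$. The complex line through $p$ and $q$ misses the origin. After a unitary change it is $\{z_1=s,\ z'=0\}$, with $0<s<1$. Set
$$\alpha=\frac{p_n}{\sqrt{1-s^2}},\qquad \beta=\frac{q_n}{\sqrt{1-s^2}},\qquad t=\frac{1-|\alpha|}2,\qquad b_0(\zeta)=\frac{\zeta-\beta}{1-\bar\beta\zeta}.$$
Both $\alpha$ and $\beta$ lie in the open unit disc. Define $\gamma>0$ by
$$\max_{|\zeta-\alpha|\le t}|b_0|=e^{-2\gamma}.$$
Choose $\theta\in(0,1)$ with $2\theta\log(s/4)>-\varepsilon$.

Choose $\kappa>0$ so small that $e^{3\kappa}<2$, that $b_0$ is holomorphic near $\Delta=\{|\zeta|\le e^{3\kappa}\}$, and that
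$$|\zeta-\alpha|\ge 3t/2,\qquad\big|\log|b_0|\big|\le\theta\gamma/10\qquad\text{on }\mathcal A=\{e^{-\kappa}\le|\zeta|\le e^{3\kappa}\}.$$
Then $b=e^{-\theta\gamma/5}b_0$ satisfies
$$|b|\le e^{-\theta\gamma/10}\ \text{ on }\Delta,\qquad |b|\ge e^{-3\theta\gamma/10}\ \text{ on }\mathcal A.\tag{1}$$

On $\overline{\mathbb B}$ we have $|z_n|\sqrt{1-s^2}\le|1-sz_1|$. Approximating $\sqrt{1-s^2}/(1-sz_1)$ on the closed unit disc, we find a polynomial $g$ with $g(s)=(1-s^2)^{-1/2}$ such that
$$\zeta(z):=z_ng(z_1)\quad\text{satisfies}\quad|\zeta|<e^\kappa\ \text{ on }\overline{\mathbb B}.$$
Thus $\zeta(p)=\alpha$ and $\zeta(q)=\beta$. With $d=\lceil ck\rceil$, put
$$y=\zeta-\alpha,\qquad x_1=z_1-s-y\,(e^{-2\kappa}\zeta)^d,\qquad x'=cz',\qquad\sigma=\kappa c/2.$$
We regard $b$ as a function of $z$ through $\zeta$. Note that $x_1\to z_1-s$ uniformly on $\overline{\mathbb B}$ as $k\to\infty$.

*Properties common to both cases.* We have $\log^+|x_1|\le C(ck+2)\log(e+\|z\|)$, with $C$ independent of $c$ and $k$. Fix $c\le\varepsilon$ with $8Cc\le\varepsilon$. For large $k$,
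$$\tfrac2k\log^+|x_1|+2\log^+|x'|\le\lambda_\varepsilon-\varepsilon/2\quad\text{on }\mathbb C^n.\tag{2}$$

Put $\Lambda=\max(|x|,|y|)$ and $C_0=\max(1,\max_D|y|)$. There is $C_1\ge1$ such that
$$C_1^{-1}\|z-p\|\le\Lambda\le C_1\|z-p\|\quad\text{whenever }\min(\Lambda,\|z-p\|)\le C_1^{-1}.\tag{3}$$
This is clear in the outer case. In the inner case, small $|y|$ forces $|\zeta|\le1$. Then $\Lambda$ is within a factor $2$ of $\max(|z_1-s|,|cz'|,|y|)$, and (3) follows from $z_n=\zeta/g(z_1)$ and $g(s)\ne0$.

For sufficiently small $\rho\in(0,1)$, consider the tube
$$T=\{z\in\Omega_k:|x|\le\rho\}.$$
There are constants $0<b_2\le b_1<1$ such that, for all large $k$:

**(T1)** $b$ is holomorphic near $T$, $|b|\le b_1$ on $T$, and $|b|\ge b_2$ on $T\setminus B$.

**(T2)** In the outer case $T\cap S=\emptyset$. In the inner case $\zeta(T\cap S)\subset\mathcal A$.

Only the inner case needs proof. If $z\in\Omega_k$ and $|\zeta|\ge e^{3\kappa}$, then
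$$|x_1|\ge(1-|\alpha|)e^{\kappa ck}-e^{\kappa ck/2}-1>1.$$
So $\zeta(T)\subset\Delta$, and (1) gives the upper bound in (T1).

Suppose $z\in T$ and $\zeta$ is close to $\beta$. Then $|z_1-s|\le\rho+2e^{-2\kappa d}$, $|z'|\le\rho/c$ and $z_n=\zeta/g(z_1)$. Hence $z$ is close to $q$ and lies in $B$. Since $\beta$ is the only zero of $b$, the lower bound in (T1) follows.

Finally, for small $\rho$ and large $k$, the set $T\cap S$ lies in a small neighbourhood of the circle $S\cap\{z_1=s,z'=0\}$. On that circle $|\zeta|=1$, which gives (T2).

### Step 2. Modifying $U$ near $p$

Fix $a'\in(a,1)$. By (3) and nondegeneracy, there is a ball $V''\Subset V$ centred at $p$ with
$$|U-\log\Lambda|\le C_2\quad\text{on }\overline{V''}\setminus\{p\}.$$
Choose $L\ge C_2+1$, independent of $k$, such that $a'\log\Lambda-L<U$ on $\partial V''$. Put
$$\widetilde U=\max(U,\ a'\log\Lambda-L)\ \text{ on }V'',\qquad\widetilde U=U\ \text{ elsewhere}.$$
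This function is psh, and $\widetilde U\le aU-1<0$ on $V$.

Since $a'<1$, we can now fix $\rho$ so small that (T1) and (T2) hold and
$$\{\Lambda\le2\rho\}\subset V'',\qquad\widetilde U=a'\log\Lambda-L\ \text{ on }\{\Lambda\le2\rho\}.\tag{4}$$

### Step 3. Gluing local maxima

Put $h=b^M$ and $r=b_1^M$, so that $|h|\le r$ on $T$. Take $M$ so large that $2r\le(\rho/16)^2$. Define
$$N=\max(|x_1|,|x'|^k),$$
and, on $T$,
$$F=x_1y^k+h^k,\qquad E=\max\big(|F|,\ |x_1||x|^k,\ |x'|^k\Lambda^k\big).$$

If $h$ were zero, $E$ would equal $N\Lambda^k$. Hence $|E-N\Lambda^k|\le r^k$. On $T$ we have $N\ge|x|^k$, so $N\Lambda^k\ge(\rho/16)^{2k}\ge2r^k$ where $|x|\ge\rho/16$. Therefore
$$\tfrac12N\Lambda^k\le E\le\tfrac32N\Lambda^k\qquad\text{where }\rho/16\le|x|\le\rho.\tag{5}$$

Define $H$ on $\Omega_k$ by
$$H=\begin{cases}E,&|x|<\rho/16,\\[2pt] \max\big(E,\ 4\rho^{-1}|x|N\Lambda^k\big),&\rho/16\le|x|\le\rho,\\[2pt] 4\rho^{-1}|x|N\Lambda^k,&|x|>\rho.\end{cases}$$
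By (5), the first formula holds throughout $\{|x|<\rho/8\}$ and the last throughout $\{|x|>\rho/2\}$. So $H$ is locally a finite maximum of moduli of holomorphic functions, and $\log H$ is psh.

Put
$$\tau=\tfrac1k\log H-\log\Lambda\quad\text{on }\Omega_k\setminus\{p\}.$$
This function is psh on $\{\Lambda>\rho\}$. Indeed, it equals $\frac1k\log(4|x|N/\rho)$ where $|x|>\rho/2$. Near every other point of that set, $\log\Lambda=\log|y|$ is pluriharmonic.

Define
$$w=\widetilde U+a'\tau\ \text{ on }V,\qquad w=a'\tau\ \text{ on }\Omega_k\setminus V.$$
By (4),
$$w=\tfrac{a'}k\log H-L\quad\text{on }\{\Lambda<2\rho\},\tag{6}$$
and we use this formula at $p$ as well. This proves (W1), with $\widehat w=a'\tau$.

### Step 4. Proof of (W2) and (W4)

We have $H\le4\rho^{-1}\max(1,|x|)N\Lambda^k+r^k$ everywhere. So, where $\Lambda\ge r$, inequality (2) gives for large $k$
$$\tau\le\tfrac1k\log(5/\rho)+\tfrac2k\log^+|x_1|+2\log^+|x'|\le\lambda_\varepsilon.\tag{7}$$

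On $T$ define the barrier
$$m=\max\big(\log|x|,\ \tfrac1k\log|F|\big).$$
Where it is finite, $m$ is locally a maximum of at most $n$ pluriharmonic functions.

On $T\cap D$ we have $\Lambda\le C_0$, and (5) gives $H\le8E\le8C_0^ke^{km}$. Use (6) where $\Lambda<2\rho$, and $w\le a'\tau$ elsewhere. This yields
$$w\le a'm+\log(8C_0/\rho)\quad\text{on }T\cap D.\tag{8}$$
Set $C_3=K+1+\log(8C_0/\rho)$.

Let $V'=\{\|z-p\|<C_1r\}$, with $M$ large. By (3), $\Lambda\ge r$ off $V'$, and $\Lambda\le C_1^2r<\rho$ on $\overline{V'}$. Thus $\overline{V'}\subset V''$ and
$$m\le\log(2C_1^2r)\ \text{ on }\overline{V'},\qquad\mu\ge a(\log r-C_2).$$
Since $a'>a$ and $r\to0$ as $M\to\infty$, for large $M$ we obtain
$$a'm+C_3\le\mu\quad\text{on }\overline{V'}.\tag{9}$$

Now (8) and (9) give $w\le\mu<0$ on $\overline{V'}$. By (7), $w\le aU-1+\lambda_\varepsilon\le aU<0$ on $V\setminus V'$, and $w\le\lambda_\varepsilon$ off $V$. This proves (W2).

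At a point of $(T\cap D)\setminus B$ where $m\le0$, property (T1) gives
$$b_2^{Mk}\le|h|^k\le|F|+|x|C_0^k\le2C_0^ke^m.$$
Hence, with $A_1=\log(2C_0/b_2^M)$,
$$a'm\ge-A_1k\quad\text{on }(T\cap D)\setminus B.\tag{10}$$
In particular, $m$ is finite and continuous on this set.

Let $G$ and $v$ be as in (W4). Since $w\le1$ on $D$, the maximum principle gives $v\le K+1$ on $\overline G$. Thus $v\le a'm+C_3$ on $\overline G\cap\{|x|=\rho\}$, where $m\ge\log\rho$. The same inequality holds on $\partial G\cap T$, by (8) and (10).

Lemma 1, applied on $G\cap\{|x|<\rho\}$, gives $v\le a'm+C_3$ on $\overline G\cap T$. Together with (9), this proves (W4).

### Step 5. Proof of (W3)

On $S$ we have $w=a'\tau$. Since $\psi$ will be nonpositive, it suffices to show $\tau\ge\psi$ on $S$. By (5),
$$\tau\ge\tfrac1k\log(|x_1|/2)\quad\text{where }|x|\ge\rho/16.\tag{11}$$
In the outer case this applies on all of $S$, where $|x_1|\ge s-1$. So $\psi=-\varepsilon/2$ works for large $k$.

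In the inner case write
$$\Gamma(\zeta):=\frac{b(\zeta)^{Mk}}{(\zeta-\alpha)^k}=P(\zeta)+Q(\zeta),$$
where $P$ is the principal part at $\alpha$ and $Q$ is holomorphic near $\Delta$. Cauchy's formula on the circle of radius $t$ about $\alpha$, together with (1), gives on $\mathcal A$
$$|P|\le2\big(e^{-2\gamma M}/t\big)^k,\qquad \big(e^{-3\theta\gamma M/10}/3\big)^k\le|\Gamma|\le(r/t)^k.$$

Put $X=\gamma Mk$. We now fix $M$, large enough for the previous steps and so large that, for all $k\ge1$,
$$|P|\le e^{-X},\qquad4e^{-\theta X/3}\le|\Gamma|\le2^{-k}\qquad\text{on }\mathcal A.\tag{12}$$
By the maximum principle, $Q\to0$ uniformly on $\Delta$ as $k\to\infty$. Define
$$\psi=\theta\log\frac{|x_1|}4+\theta\log\frac{|x_1+Q(\zeta)|}4.$$
This function is psh near $\overline{\mathbb B}$, and for large $k$ both summands are nonpositive on $\overline{\mathbb B}$. Also $\psi(0)\to2\theta\log(s/4)>-\varepsilon$.

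Take $k\ge1/\theta$ and let $z\in S$. If $|x|\ge\rho/16$, then (11) gives $\tau\ge\psi$. Otherwise $H=E$, and (T2) and (4) give $\zeta\in\mathcal A$ and $\Lambda=|y|\le3$. The first two terms in the definition of $E$ then give
$$\tau\ge\max\big(\tfrac1k\log|x_1+\Gamma|,\ \ 2\log|x_1|-\log3\big).\tag{13}$$
There are two cases.

- If $|x_1+Q|\ge2e^{-X}$, then $|x_1+\Gamma|\ge|x_1+Q|/2$ by (12). The first term of (13) gives $\tau\ge\psi$.

- If $|x_1+Q|<2e^{-X}$, then (12) gives $|x_1|\ge|\Gamma|-3e^{-X}\ge e^{-\theta X/3}$. For large $k$, the second term of (13) gives
$$\tau\ge-\tfrac23\theta X-\log3\ge-\theta X\ge\theta\log\frac{|x_1+Q|}4\ge\psi.$$

This proves (W3) and the lemma. ∎

## 4. Proof of Theorem A

We first move all poles at once.

**Proposition 4.** *Let $\omega$ be as in Theorem A, and let $u\in\mathcal C$ satisfy $u<\omega$. Let $B\subset\mathbb B$ be an open ball, $D$ a closed ball centred at $0$, and $\delta>0$. There are $u'\in\mathcal C$ and $\psi\in\mathcal P(\mathbb B)$ such that:*

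**(a)** *$u'<\omega$ on $\mathbb C^n$ and $u'\le u$ on $D$.*

**(b)** *$\psi\le0$, $\psi(0)\ge-\delta$, and $u'\ge u+\psi$ on $S$.*

**(c)** *If $G\subset D\setminus B$ is open, $v\in\mathcal P(G)$, and $v\le u'$ on $\partial G$, then $v\le u$ on $G$.*

*Proof.* **Choices.** By Lemma 2 there is $U=\nu\log|\Phi|$ with
$$U\le u-\delta/4\ \text{ on }\mathbb C^n,\qquad U\ge u-\delta/2\ \text{ on }S.$$
Dividing $u,\omega,\delta$ by $\nu$, we may assume $\nu=1$. The finite set $Z=\Phi^{-1}(0)$ misses $S\cup\{0\}$. Enlarge $D$ so that its interior contains $Z$.

Let $K_0=\max(0,\max_DU)$. Choose $a<1$ so close to $1$ that
$$U^+:=aU+(1-a)K_0+\delta/8\le u\quad\text{on }D.$$
Note that $U+\delta/8\le U^+$ and $aU+\delta/8\le U^+$ on $D$.

Choose balls $V_p\subset D$ centred at the points $p\in Z$, with disjoint closures that miss $S$. Take them so small that, on each of them,
$$U\le aU-1,\qquad aU+\delta/8\le\min_Du.$$
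Put $J=\#Z+1$, and choose $\varepsilon$ so small that
$$J\lambda_\varepsilon\le\min(1,\delta/8)\ \text{ on }D,\qquad u+J\lambda_\varepsilon<\omega\ \text{ on }\mathbb C^n.$$
The second condition can be met because $\omega-u$ is continuous, positive, and grows faster than logarithmically.

Apply Lemma 3 to each $p\in Z$, with $K=K_0+1$. We obtain $V_p',V_p'',\mu_p$ and, for all large $k$, functions $w_p,\widehat w_p,\psi_p$. The lemma remains true if $\sigma$ is decreased or $A_1$ is increased, so we take these two constants independent of $p$.

**Construction.** On $\Omega_k$ define
$$\phi=\sum_pw_p\ \text{ on }\bigcup_pV_p,\qquad\phi=U+\sum_pw_p\ \text{ elsewhere}.$$
By (W1), $\phi$ is psh on each $V_p$ and equals $U+\sum_p\widehat w_p$ off $\bigcup_p\overline{V_p''}$. So $\phi$ is psh on $\Omega_k$, and $e^\phi$ is continuous. By (W2),
$$\phi\le U^+\le u\ \text{ on }D\setminus\bigcup_pV_p',\qquad\phi\le\mu_p+\delta/8\le u\ \text{ on }\overline{V_p'}.\tag{14}$$
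Moreover $\phi\le u+J\lambda_\varepsilon<\omega$ on $\Omega_k$. In particular $\phi\le Ck$ on $\Omega_k$, with $C>0$ independent of $k$.

Fix $A$ with $A\sigma/2-2A_1>C$, and put $\chi=A\log^+|z|-2A_1k$. For large $k$ we have $\chi>\phi$ near $\partial\Omega_k$. Hence
$$u'=\max(\phi,\chi)\ \text{ on }\Omega_k,\qquad u'=\chi\ \text{ elsewhere}$$
defines an element of $\mathcal C$.

The constant $A$ and the balls $V_p'$ do not depend on $k$. We can therefore fix $k$ so large that, in addition,
$$\chi<\omega\ \text{ on }\mathbb C^n,\qquad\chi\le-A_1k\le u\ \text{ on }D,\qquad-A_1k\le U^+\ \text{ on }D\setminus\bigcup_pV_p'.\tag{15}$$

**Verification.** Property (a) follows from (14), (15) and $\phi<\omega$. Property (b) follows from (W3), with $\psi=-\delta/2+\sum_p\psi_p$, because $J\varepsilon\le\delta/8$.

For (c), let $G$ and $v$ be given. For each $p$ we have $\phi\le w_p+K_0+1$ on $D$. So $v\le\max(w_p+K,-A_1k)$ on $\partial G$, and (W4) gives
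$$v\le\mu_p\le u\quad\text{on }\overline G\cap\overline{V_p'}.$$
Since $\mu_p\le U^+$ on $\partial V_p'$, we have $v\le U^+$ on $\overline G\cap\partial V_p'$. By (14) and (15), $v\le U^+$ also holds on $\partial G\setminus\bigcup_pV_p'$.

Off $Z$, the function $U^+$ is locally a maximum of at most $n$ pluriharmonic functions. Lemma 1 gives $v\le U^+\le u$ on $G\setminus\bigcup_p\overline{V_p'}$. This proves (c). ∎

**Proof of Theorem A.** Start with
$$u_0=\max\big(\log(\sqrt n\,|z|),\,-2\big)\in\mathcal C.$$
Then $u_0\ge0$ on $S$ and $u_0(0)=-2$. Adding a constant to $\omega$, to be subtracted from $u$ at the end, we may assume $u_0<\omega$.

Let $(B_j)_{j\ge0}$ list the balls in $\mathbb B$ with rational centre and radius, each one infinitely often. Put $D_j=\{\|z\|\le j+2\}$. Apply Proposition 4 inductively to $u_j,B_j,D_j$ and $\delta=2^{-j-1}$, obtaining $u_{j+1}$ and $\psi_j$.

On each compact set the sequence $u_j$ is eventually decreasing. Its limit $u\le\omega$ is therefore psh or identically $-\infty$.

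*Failure of maximality.* The function $\Psi=\sum_j\psi_j$ is a decreasing limit of elements of $\mathcal P(\mathbb B)$, and $\Psi(0)\ge-1$. So $\Psi\in\mathcal P(\mathbb B)$. By (b), $\Psi\le u$ on $S$. Since $\max_S\Psi\ge\Psi(0)$, we have $u\not\equiv-\infty$. But
$$u(0)\le-2<-1\le\Psi(0).$$
Thus $u$ is not maximal on any open set containing $\overline{\mathbb B}$.

*Maximality on all other open sets.* Suppose $\overline{\mathbb B}\not\subset\Omega$. Let $G\Subset\Omega$ be open, and let $v\in\mathcal P(G)$ satisfy $v\le u$ on $\partial G$. The open set $\mathbb B\setminus\overline G$ is nonempty. Hence $\overline G\subset D_j\setminus B_j$ for infinitely many $j$.

For each such $j$ we have $v\le u\le u_{j+1}$ on $\partial G$, so (c) gives $v\le u_j$ on $G$. Letting $j\to\infty$ along these indices gives $v\le u$ on $G$. ∎

## 5. Proof of Theorem B

Let $W$ be an open ball. Cegrell's class $\mathcal E_0(W)$ consists of the bounded psh functions with zero boundary values and finite Monge–Ampère mass. The class $\mathcal F(W)$ consists of the decreasing limits of sequences in $\mathcal E_0(W)$ with uniformly bounded masses. Besides Bedford–Taylor theory, we use three standard facts.

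1. For $g\in\mathcal E_0(W)$, one has $\int_W|g|^n\,dV\le C_W\int_W(dd^cg)^n$ [B1].
2. If $g\le g'\le0$ with $g'$ psh, and $g$ belongs to $\mathcal E_0(W)$ or $\mathcal F(W)$, then $g'$ belongs to the same class and has no larger mass [C].
3. A locally maximal $g\in\mathcal F(W)$ satisfies $(dd^cg)^n=0$ [B2, Proposition 2.2; B3], and hence $g=0$ [C].

Let $v\ge u$ be psh on $\Omega$, with $v=u$ off a compact set $K$. We must show $v\le u$. Choose an open set $G$ with $K\subset G\Subset\Omega$, and a ball $W\Supset G$. Choose $\chi\in C_c(\Omega\cap W)$ with $0\le\chi\le1$ and $\chi=1$ on $G$.

**First, we find $g\in\mathcal F(W)$ with $v+g\le u$ on $G$.** Passing to a subsequence of $(u_j)$ and mollifying, we obtain smooth psh functions $\tilde u_j\ge u$ near $\operatorname{supp}\chi$ such that
$$\tilde u_j\to u\ \text{ in }L^1(G),\qquad\sup_j\int\chi\,(dd^c\tilde u_j)^n<\infty.$$
By [BT1] there are continuous $g_j\in\mathcal E_0(W)$ with $(dd^cg_j)^n=\chi(dd^c\tilde u_j)^n$.

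The bounded psh function $\max(v,\min_{\overline G}\tilde u_j)+g_j$ is at most $\tilde u_j$ on $G\setminus K$. Its Monge–Ampère measure dominates that of $\tilde u_j$ on $G$. The comparison principle [BT2] gives
$$v+g_j\le\tilde u_j\quad\text{on }G.$$

By fact 1, after passing to a subsequence, $g_j$ converges in $L^1_{\rm loc}(W)$ to a psh function $g$. The functions $(\sup_{i\ge j}g_i)^*$ decrease to $g$, so $g\in\mathcal F(W)$ by fact 2. The inequality $v+g\le u$ holds almost everywhere on $G$, and hence everywhere on $G$.

**Second, we show that the largest such correction is zero.** Put
$$\widehat g=\big(\sup\{\varphi\text{ psh on }W:\ \varphi\le0,\ \ v+\varphi\le u\text{ on }G\}\big)^*.$$
Again $v+\widehat g\le u$ holds almost everywhere, hence everywhere, on $G$. Since $g\le\widehat g\le0$, we have $\widehat g\in\mathcal F(W)$.

Every point of $W$ lies in a ball $W'\Subset W$ of one of two kinds: either $W'\cap K=\emptyset$, or $W'\subset G$ and $u$ is maximal on $W'$. Let $\varphi\ge\widehat g$ be psh on $W$ and equal to $\widehat g$ off a compact subset of $W'$. Then $\varphi\le0$ by the maximum principle.

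We also have $v+\varphi\le u$ on $G\cap W'$. For the first kind of ball this holds because $v=u$ there. For the second it follows from the maximality of $u$ on $W'$. So $\varphi$ belongs to the family defining $\widehat g$, and $\varphi=\widehat g$.

Thus $\widehat g$ is locally maximal. Fact 3 gives $\widehat g=0$, so $v\le u$. This proves the first assertion of Theorem B.

Finally, suppose $u\le A\log^+\|z\|+C$ on $\mathbb C^n$. The mass comparison for the Lelong class [K, §5.6] gives, for all $j$,
$$\int_{\mathbb C^n}(dd^c\max(u,-j))^n\le A^n\int_{\mathbb C^n}(dd^c\log^+\|z\|)^n<\infty.$$
So the first assertion applies with $u_j=\max(u,-j)$. ∎

## References

[ABW] M. Andersson, Z. Błocki, E. Wulcan, *On a Monge–Ampère operator for plurisubharmonic functions with analytic singularities*, arXiv:1705.09274.

[BT1] E. Bedford, B. A. Taylor, *The Dirichlet problem for a complex Monge–Ampère equation*, Invent. Math. 37 (1976).

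[BT2] E. Bedford, B. A. Taylor, *A new capacity for plurisubharmonic functions*, Acta Math. 149 (1982).

[Bi] E. Bishop, *Mappings of partially analytic spaces*, Amer. J. Math. 83 (1961).

[B1] Z. Błocki, *Estimates for the complex Monge–Ampère operator*, Bull. Polish Acad. Sci. Math. 41 (1993).

[B2] Z. Błocki, *On the definition of the Monge–Ampère operator in $\mathbb C^2$*, Math. Ann. 328 (2004).

[B3] Z. Błocki, *The domain of definition of the complex Monge–Ampère operator*, Amer. J. Math. 128 (2006).

[C] U. Cegrell, *The general definition of the complex Monge–Ampère operator*, Ann. Inst. Fourier 54 (2004).

[DGZ] S. Dinew, V. Guedj, A. Zeriahi, *Open problems in pluripotential theory*, arXiv:1511.00705.

[DH1] Thai Duong Do, Pham Hoang Hiep, *Local-to-global maximality for plurisubharmonic functions with locally analytic singularities*, arXiv:2610.05937.

[DH2] Thai Duong Do, Pham Hoang Hiep, *Comparison principles for local plurisubharmonic potentials on complex manifolds and applications*, arXiv:2610.05948.

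[DT] Nguyen Quang Dieu, Nguyen Thi Minh Thao, *Maximal plurisubharmonic functions on complex manifolds*, arXiv:2611.39606.

[EK] M. El Kadiri, *A note on maximal plurifinely plurisubharmonic functions*, Ann. Polon. Math. 120 (2017).

[F] W. Fulton, *Intersection Theory*, Springer, 1984.

[HL] F. R. Harvey, H. B. Lawson, Jr., *Pluriharmonics in general potential theories*, arXiv preprint, December 2017.

[K] M. Klimek, *Pluripotential Theory*, Oxford University Press, 1991.

[N] S. Nivoche, *Proof of a conjecture of Zahariuta concerning a problem of Kolmogorov on the ε-entropy*, Invent. Math. 158 (2004).

[P] E. A. Poletsky, *Approximation of plurisubharmonic functions by multipole Green functions*, Trans. Amer. Math. Soc. 355 (2003).

[S] A. Sadullaev, *Plurisubharmonic measures and capacities on complex manifolds*, Russian Math. Surveys 36 (1981).
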